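\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cm}{\mathbf{C}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\IGP}{\mathcal{IGP}}
\newcommand{\Ave}{\operatorname{Ave}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Dec}{\operatorname{Dec}}

\begin{document}

\title{\Large Finding a Large Submatrix of a Gaussian Matrix\\ Is as Hard as Refuting a Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the search for a $k\times k$ submatrix with a large average in an $n\times n$ matrix of independent standard Gaussians. In units of $\sqrt{2\log n/k}$ the optimum is $\sqrt2$, while the best known polynomial time algorithm reaches $4/3$. On the basis of an overlap gap, Gamarnik and Li conjectured that no polynomial time algorithm exceeds $\alpha^*=5\sqrt2/(3\sqrt3)\approx1.3608$, and that hardness in fact begins below $\alpha^*$. The existing evidence concerns restricted classes of algorithms.

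We prove both statements for all polynomial time algorithms, for growing $k=o(\log n)$, under a nondeterministic form of the planted clique conjecture. The assumption is that a random graph has no polynomial size certificate against a clique planted below the spectral threshold, according to an explicit non-uniform prior. It implies that no algorithm exceeds $1.3487$. With the usual uniform prior we obtain $1.3988$. We also obtain a constant factor gap for Karp's problem: no polynomial time algorithm finds a clique of size $1.99\log_2n$ in $\G(n,1/2)$. A stronger assumption gives the exact threshold $4/3$.

These problems have no planted structure and superpolynomially many solutions, yet the main assumption concerns only polynomial size circuits. We show that an algorithm for finding solutions yields short descriptions of a planted one. We then use a planted clique to hide an algebraic family of decoy solutions which is too large for such descriptions to exist.
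\end{abstract}

\section{Introduction}

Let $\Cm^n$ be an $n\times n$ matrix of independent standard Gaussian variables. We want to find, efficiently, $k$ rows and $k$ columns whose $k^2$ common entries have a large average. This is the null model for the biclustering methods of~\cite{SWPN}. Say that a submatrix has \emph{value} $\alpha$ if its average is at least $\alpha\sqrt{2\log n/k}$. Bhamidi, Dey and Nobel~\cite{BDN} showed that for $k=n^{o(1)}$ the largest value is $\sqrt2+o(1)$ with high probability (w.h.p.). Gamarnik and Li~\cite{GL} introduced the Incremental Greedy Procedure ($\IGP$), which reaches $4/3-o(1)$ as $k$ grows, and asked where the algorithmic threshold lies. They found that pairs of submatrices exhibit the Overlap Gap Property (OGP) above $\alpha^*=5\sqrt2/(3\sqrt3)$. They conjectured that for growing $k$ no polynomial time algorithm passes $\alpha^*$, and further that the hard regime starts below it. The question is a relative of Karp's problem~\cite{Karp}: the largest clique of $\G(n,1/2)$ has size about $2\log_2n$, and no efficient algorithm is known to find one of size $(1+\epsilon)\log_2n$.

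Progress on such questions has come from restricting the algorithm. Versions of the OGP rule out local algorithms, low degree polynomials and Lipschitz algorithms in many models~\cite{GS,GJW,HS}. For cliques there are lower bounds against bounded depth circuits~\cite{Ros}. The work closest to ours is that of Bhamidi, Gamarnik and Gong~\cite{BGG}, who proved that $4/3$ is optimal among online algorithms. However, the OGP alone does not imply hardness for general algorithms~\cite{LS}, so one would like a reduction from an established hard problem. Reductions from the planted clique problem are plentiful for \emph{planted} models~\cite{MW,BBH,BB}. Reductions from lattice problems are known for number partitioning and the symmetric perceptron~\cite{VV}. We are not aware of a reduction which gives a constant factor gap for the submatrix problem or for Karp's problem.

The difficulty is easy to describe. One can plant a solution and hope that the algorithm returns it, using the comparison of planted and unplanted laws of Juels and Peinado~\cite{JP}. But at a constant factor from the optimum there are $n^{\Omega(k)}$ other solutions, so this succeeds with probability $n^{-\Omega(k)}$. That contradicts no assumption about polynomial time. One could repeat the experiment and assume a running time lower bound of the form $n^{\Omega(k)}$. Such assumptions look much less safe after the announced refutation of the Exponential Time Hypothesis~\cite{ETH}.

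Our main result is a reduction which overcomes this difficulty. We assume that a random graph has no polynomial size \emph{certificate} distinguishing it from a graph with a clique planted below the spectral threshold. We conclude, for growing $k=o(\log n)$, that no polynomial time algorithm reaches the value $1.3487$. Thus both conjectures of~\cite{GL} hold in this range under our assumption, and $\IGP$ is within $1.2\%$ of the best polynomial time algorithm. This constant requires the clique to be drawn from a particular non-uniform prior. The uniform prior gives $1.3988<\sqrt2$, and it also rules out finding cliques of size $1.99\log_2n$ in $\G(n,1/2)$.

The proof has three steps.
\begin{enumerate}
\item An optimization algorithm recovers a planted solution with some tiny probability $\zeta$. We turn this into a description of a typical planted solution by about $\log_2(1/\zeta)$ bits, which can be decoded efficiently given the instance. The description may be hard to find, but it is easy to check.
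\item We construct instances in which the planted solution is one of many more than $1/\zeta$ equally plausible candidates. These decoys come from subspaces of $\F_q^{2r}$ on which a bilinear form vanishes, and they occupy fewer than $\sqrt n$ rows and columns. By counting, the planted solution now has no short description.
\item We map a graph to an instance together with a known solution, so that a planted clique in the graph switches the decoys on. A short description of the known solution then certifies that no clique was planted.
\end{enumerate}
A concavity argument converts the resulting inequalities into a bound on the average, whatever the shape of the submatrix returned by the algorithm.

Several ingredients are borrowed. Replacing a random string by a short index is a standard use of hashing~\cite{GSi,PP}. Drucker~\cite{Dru} derived nondeterministic refutations from SAT solvers with tiny success probability, in the worst case. Embedding an instance in a larger one to amplify success is an idea of Hirahara and Shimizu~\cite{HiS}. The decoys play the role of a lossy key in cryptography~\cite{PW}, and random subsets of orthogonality graphs over finite fields are familiar from Ramsey theory~\cite{CF}. Our conversions of single entries are simple cases of those in~\cite{MW,BBH}.

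Section~\ref{sec:main} states the hypotheses and the results. Sections~\ref{sec:matrix} and~\ref{sec:clique} derive the results on submatrices and on cliques from a bound on the probability of guessing a planted solution. That bound is the technical core of the paper and is proved in Section~\ref{sec:guess}. Section~\ref{sec:open} lists open questions.

We use the following conventions. Logarithms are natural unless a base is shown, $x_+=\max(x,0)$, and $\Ave(V)$ is the average entry of a matrix $V$. Asymptotic statements refer to a sequence of parameters along which $n$ (or $m$, or $N$) tends to infinity, not necessarily through all integers. An \emph{algorithm} is a sequence of randomized Boolean circuits of polynomial size, which includes every randomized polynomial time algorithm. Real entries are presented with polynomially many digits. Our circuits sample from explicit distributions using fair coins. This can be done with exponentially small error in total variation, which we ignore, since the success probabilities that matter are at least $\exp(-O(\log^2n))$.

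\section{Main Results}\label{sec:main}

Given $\pi=(\pi_1,\ldots,\pi_N)\in[0,1]^N$, let $\G(N,p,\pi)$ be the following random graph. Sample $\G(N,p)$, select each vertex $i$ independently with probability $\pi_i$, and join all pairs of selected vertices.

\begin{definition}
A \emph{refuter} for a sequence $(N,p,\pi)$ is a sequence of Boolean circuits $\mathcal V(R,y)$ of size $N^{O(1)}$ with the following property. The probability that there exists $y$ with $\mathcal V(R,y)=1$ tends to $1$ when $R\sim\G(N,p)$, and tends to $0$ when $R\sim\G(N,p,\pi)$.
\end{definition}

We consider a uniform prior, with a parameter $\beta\in(0,1/2]$, and a graded prior.

\medskip\noindent\textbf{Hypothesis U$(\beta)$.} \emph{For every $\epsilon>0$ and every sequence $(N,p)$ with $p\le1/2$ and $p=N^{-o(1)}$, there is no refuter for $\pi_i=N^{\beta-1-\epsilon}$.}

\medskip\noindent\textbf{Hypothesis G.} \emph{The same holds for $\pi_i=N^{-\epsilon}i^{-1/2}$.}

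\medskip
Hypothesis U$(1/2)$ is the planted clique conjecture, for cliques of size about $N^{1/2-\epsilon}$, strengthened by allowing the test to use a certificate of randomness. Nondeterministic hardness of this kind was introduced by Rudich~\cite{Rud}. The known certificates are essentially spectral and stop at size $N^{1/2-o(1)}$, as do the known algorithms~\cite{AKS}. Lower bounds are known for several proof systems, for instance~\cite{BHK,ABD}. Certificates are known to help by a polynomial factor for random 3-SAT~\cite{FKO}, and for this reason we also treat arbitrarily small $\beta$.

Under the graded prior the clique again has size of order $N^{1/2-\epsilon}$. Any set of $j$ vertices contains at most $2N^{-\epsilon}\sqrt j$ clique vertices in expectation, so the clique is below the spectral threshold at every scale. Hypothesis G is a nondeterministic version of a case of the secret leakage conjecture of Brennan and Bresler~\cite{BB}. Neither hypothesis asserts anything beyond superpolynomial hardness.

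Define
\[
A(a)=\frac23\Big(\sqrt a+\frac1{\sqrt a}\Big),\qquad 1\le a\le2 .
\]
This function is increasing, and the three values which appear in~\cite{GL} are $A(1)=4/3$, $A(3/2)=\alpha^*$ and $A(2)=\sqrt2$. Our first result concerns submatrices.

\begin{theorem}\label{thm:main}
Let $k\to\infty$ with $k=o(\log n)$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Hypothesis G holds and $\alpha>A(1+2^{-3/2})=1.34863\ldots$
\item[(b)] Hypothesis U$(\beta)$ holds and $\alpha>A\big(1+\sqrt{1-\beta^2}\big)$.
\end{enumerate}
Then for every algorithm there is $c>0$ such that, for all large $n$, the $k\times k$ submatrix $\Cm^n_{I,J}$ which it outputs satisfies
\[
\pr\left(\Ave(\Cm^n_{I,J})\ge\alpha\sqrt{\frac{2\log n}{k}}\right)\le n^{-ck}.
\]
\end{theorem}

The constant in (a) is smaller than $\alpha^*$. The constant in (b) is smaller than $\sqrt2$ for every $\beta>0$, and equals $\sqrt3-1/3=1.39871\ldots$ for $\beta=1/2$. For a given sequence $k$, the hypotheses are used only at densities $p=n^{-M/k}$ with $M$ constant.

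Next we turn to Karp's problem.

\begin{theorem}\label{thm:clique}
\begin{enumerate}
\item[(a)] Suppose Hypothesis U$(\beta)$ holds at the single density $p=1/2$. Then there is $x=x(\beta)<2$ such that every algorithm finds a clique of size at least $x\log_2n$ in $\G(n,1/2)$ with probability $o(1)$. For $\beta=1/2$ one can take $x=1.99$.
\item[(b)] Suppose Hypothesis G holds, $p\to0$, $p=n^{-o(1)}$ and $x>1+1/\sqrt2$. Then every algorithm finds a clique of size at least $x\log_{1/p}n$ in $\G(n,p)$ with probability $o(1)$.
\end{enumerate}
\end{theorem}

The bound in (b) is a fraction $1/2+1/(2\sqrt2)$ of the optimum. The same fraction arises from the pairwise OGP for independent sets in~\cite{GS}, where it is a barrier for local algorithms.

Both theorems rest on a result about a planted partite model. Let $F$ be the complete bipartite graph $K_{k,k}$ or the complete graph $K_k$, and let $h\in\{2k,k\}$ be its number of vertices. For each vertex $a$ of $F$ take a set $P_a$ of size $m$, called a \emph{part}, the parts being disjoint. A \emph{transversal} $t=(t_a)$ is a choice of one vertex in each part. Given $\bp=(p_{ab})_{ab\in F}$, let $\pr_{m,\bp}$ be the law of the following pair $(G,T)$. The transversal $T$ is uniform. For each edge $ab$ of $F$, the graph $G$ contains $T_aT_b$, and contains every other pair in $P_a\times P_b$ independently with probability $p_{ab}$. A \emph{guesser} is an algorithm which receives $G$, and its \emph{success probability} is the probability that it outputs $T$.

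\begin{theorem}\label{thm:guess}
Let $m,k\to\infty$ with $k=O(\log m)$, and let $p\le p_{ab}\le1/2$ with $p=m^{-o(1)}$. Let $q$ be a prime, let $r\ge1$ be an integer with $k-r\to\infty$, and let $\rho_{ab}\in[p_{ab},1]$. All of these may depend on $m$. Assume one of the following.
\begin{enumerate}
\item[(G)] Hypothesis G holds at density $p$. In this case put $\beta=\frac12$ and $\lambda_{ab}=\Big(\frac{\rho_{ab}^2}{p_{ab}}+\frac{(1-\rho_{ab})^2}{1-p_{ab}}\Big)^{1/2}$.
\item[(U)] Hypothesis U$(\beta)$ holds at density $p$. In this case put $\lambda_{ab}=\rho_{ab}/p_{ab}$.
\end{enumerate}
Let $d=r^2$ if $F=K_{k,k}$ and $d=r(r+1)/2$ if $F=K_k$, and set
\[
\Gamma=\max_a\prod_{b:\,ab\in F}\Big(1+\frac{\lambda_{ab}-1}{q}\Big),\qquad D=q^{d}\prod_{ab\in F}\rho_{ab}.
\]
If $q^r\Gamma\le m^{\beta+o(1)}$, then every guesser for $\pr_{m,\bp}$ has success probability at most $m^{o(k)}/D$.
\end{theorem}

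The quantity $D$ should be thought of as the number of decoys. As an illustration, consider
\begin{equation}\label{eq:homog}
F=K_{k,k},\qquad k\to\infty,\qquad k=o(\log m),\qquad p_{ab}=m^{-u/k}\ \text{ with $u>1$ fixed}.
\end{equation}
One can guess slightly more than $k/u$ vertices of $T$ on one side and recover the rest by taking common neighbors twice. This succeeds with probability $m^{-(1+o(1))k/u}$. With the parameters chosen in Section~\ref{sec:matrix}, Theorem~\ref{thm:guess} shows that under Hypothesis G no guesser does better than $m^{-(1/2-o(1))k/u}$. Our last result shows that this factor $1/2$ is all that separates Theorem~\ref{thm:main} from the optimality of $\IGP$.

\begin{theorem}\label{thm:sharp}
Suppose that for every sequence as in \eqref{eq:homog}, every guesser has success probability at most $m^{-(1-o(1))k/u}$. Then the conclusion of Theorem~\ref{thm:main} holds for every $\alpha>4/3$.
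\end{theorem}

Unlike Hypotheses G and U$(\beta)$, this assumption prescribes a constant in an exponent. We do not know how to derive it from them.

\section{Analysis of the submatrix problem}\label{sec:matrix}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:guess}, and we prove Theorem~\ref{thm:sharp}. An algorithm may return a submatrix whose entries have very different sizes, and $\IGP$ does so. The first lemma records these sizes in a matrix $V$. Square roots of matrices are taken entrywise.

\begin{lemma}\label{lem:profile}
Let $k\to\infty$ with $k=o(\log n)$, and suppose that an algorithm reaches the value $\alpha$ with probability $n^{-o(k)}$. Fix $M>0$. For large $n$ there is a $k\times k$ matrix $V$ with entries in $[k/\log_2n,M]$ such that $\Ave(\sqrt V)\ge\alpha-3/\sqrt M$ and the following holds. The model with $F=K_{k,k}$, $m=\lfloor n/k\rfloor$ and $p_{ab}=n^{-V_{ab}/k}$ has a guesser with success probability at least $n^{-k(2-\Ave(V)+o(1))}$.
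\end{lemma}

The second lemma is the concavity argument.

\begin{lemma}\label{lem:concave}
Let $W\ge0$ be a bounded random variable.
\begin{enumerate}
\item[(a)] If $2-\E W\ge\frac1{2u}-\frac12\E(W-u)_+$ for all $u>1$, then $\E\sqrt W\le A(1+2^{-3/2})$.
\item[(b)] If $\gamma\in(0,1]$ and $2-\E W\ge\frac\gamma u-\E(W-u)_+$ for all $u>1$, then $\E\sqrt W\le A(1+\sqrt{1-\gamma})$.
\end{enumerate}
\end{lemma}

We prove the two theorems first and the lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the conclusion fails, then along a subsequence the algorithm reaches $\alpha$ with probability $n^{-o(k)}$. Fix $M$ and apply Lemma~\ref{lem:profile}. Along a further subsequence, the empirical distribution of the entries of $V$ converges weakly to the law of a random variable $W\in[0,M]$. Then
\begin{equation}\label{eq:W}
\E\sqrt W\ge\alpha-3/\sqrt M,
\end{equation}
and the guesser succeeds with probability at least $n^{-k(2-\E W+o(1))}$. We have $m=n^{1-o(1)}$ and $p\le p_{ab}\le1/2$, where $p=n^{-M/k}=m^{-o(1)}$. So for any admissible choice of $q$, $r$ and $\rho_{ab}$, Theorem~\ref{thm:guess} gives
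\begin{equation}\label{eq:D}
2-\E W\ge\limsup\frac{\log D}{k\log n}.
\end{equation}
Fix $u>1$.

In case (a), take a prime $q\in[n^{u/(2k)},2n^{u/(2k)}]$, and set
\[
r=\Big\lfloor\frac{\log m}{2\log q}\Big\rfloor,\qquad \rho_{ab}=\min\big(1,q\sqrt{p_{ab}}\big).
\]
Since $k=o(\log n)$, we have $\log q=(1+o(1))\frac{u}{2k}\log n$ and $r=(1+o(1))k/u$. In particular $k-r\to\infty$. Also $\lambda_{ab}^2\le q^2+1$, so $\Gamma\le2^k=m^{o(1)}$ and $q^r\Gamma\le m^{1/2+o(1)}$. Finally $\log\rho_{ab}=-\frac{\log n}{2k}\big((V_{ab}-u)_++o(1)\big)$, uniformly in $a$ and $b$. Hence
\[
\frac{\log D}{k\log n}\longrightarrow\frac1{2u}-\frac12\E(W-u)_+ .
\]
By \eqref{eq:D}, the assumption of Lemma~\ref{lem:concave}(a) holds.

In case (b), take a prime $q\in[n^{u/k},2n^{u/k}]$, and set $r=\lfloor\beta\log m/\log q\rfloor=(1+o(1))\beta k/u$ and $\rho_{ab}=\min(1,qp_{ab})$. Then $\lambda_{ab}\le q$, so $\Gamma\le2^k$ and $q^r\Gamma\le m^{\beta+o(1)}$. Now
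\[
\frac{\log D}{k\log n}\longrightarrow\frac{\beta^2}{u}-\E(W-u)_+ ,
\]
and the assumption of Lemma~\ref{lem:concave}(b) holds with $\gamma=\beta^2$.

In both cases Lemma~\ref{lem:concave} contradicts \eqref{eq:W} when $M$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that the conclusion fails, and define $V$ and $W$ as above. Fix $u>1$ and take an instance of \eqref{eq:homog}, with density $p'=m^{-u/k}$. If $p_{ab}\ge p'$, add independent edges between $P_a$ and $P_b$ to raise the density to $p_{ab}$. Otherwise keep each edge between them with probability $p_{ab}/p'$. All planted edges survive with probability $n^{-k(\E(W-u)_++o(1))}$, and given this event the new instance has law $\pr_{m,\bp}$. Run the guesser of Lemma~\ref{lem:profile} on it. The assumption of the theorem gives $2-\E W+\E(W-u)_+\ge1/u$. By Lemma~\ref{lem:concave}(b) with $\gamma=1$ we get $\E\sqrt W\le4/3$, which contradicts \eqref{eq:W} for large $M$.
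\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
Fix $k$ disjoint sets of $m$ rows and $k$ disjoint sets of $m$ columns as the parts. We may assume that the algorithm first permutes the rows and columns at random and undoes this at the end. The location of its output is then uniform and independent of the average achieved. So the output is a transversal with probability $\big(m^k/\binom nk\big)^2\ge(2e)^{-2k}$, and it is a transversal of value $\alpha$ with probability $n^{-o(k)}$.

Let $\bar\Phi$ be the standard Gaussian tail function. The \emph{level} of a real number $x$ is the integer $l\ge1$ with $2^{-l}<\bar\Phi(x)\le2^{1-l}$. A Gaussian entry has level $l$ with probability $2^{-l}$. Since $\bar\Phi(x)\le e^{-x^2/2}$ for $x\ge0$, a number of level $l$ is at most $\sqrt{2l\log2}$. Every transversal has a $k\times k$ matrix $L$ of levels, whose sum we denote by $|L|$. The probability that some transversal has $|L|>3k\log_2n$ is at most
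\[
n^{2k}\sum_{|L|>3k\log_2n}2^{-|L|}\le n^{2k}\,n^{-5k/2}\sum_L2^{-|L|/6}=n^{-k/2}\,e^{O(k^2)}=n^{-k/2+o(k)}.
\]
The number of matrices $L$ with $|L|\le3k\log_2n$ is at most $(3e\log_2n/k)^{k^2}=n^{o(k)}$. Hence there is one such $L$ for which, with probability $n^{-o(k)}$, the output is a transversal of value $\alpha$ with levels $L$. The matrix $V'=kL/\log_2n$ satisfies $\Ave(V')\le3$ and $\Ave(\sqrt{V'})\ge\alpha$. Put $V_{ab}=\min(V'_{ab},M)$. Since $\sqrt{V'_{ab}}-\sqrt{V_{ab}}\le V'_{ab}/\sqrt M$, we have $\Ave(\sqrt V)\ge\alpha-3/\sqrt M$.

As $p_{ab}\ge2^{-L_{ab}}$, we can choose an interval $B_{ab}$ of Gaussian measure $p_{ab}$ which contains all numbers of level $L_{ab}$. Given $G$, the guesser builds an $n\times n$ matrix, sampling its entries independently. An entry in $P_a\times P_b$ is a Gaussian conditioned to lie in $B_{ab}$ if the pair is an edge of $G$, and conditioned to lie outside $B_{ab}$ otherwise. All other entries are standard Gaussians. The guesser runs the algorithm on this matrix.

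Given $T=t$, the matrix has the law of $\Cm^n$ conditioned on the event $\mathcal E_t=\{\Cm^n_{t_at_b}\in B_{ab}\text{ for all }ab\in F\}$. This event has probability $\prod p_{ab}=n^{-k\Ave(V)}$. The success probability is therefore
\[
m^{-2k}\,n^{k\Ave(V)}\sum_t\pr\big(\mathcal E_t\text{ holds and the output on $\Cm^n$ is }t\big).
\]
The sum is at least $n^{-o(k)}$ by the choice of $L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:concave}]
Let $\phi(u)=\E\min(W,u)=\E W-\E(W-u)_+$. The identity $\sqrt w=\frac14\int_0^\infty\min(w,u)u^{-3/2}du$ gives
\[
\E\sqrt W=\frac14\int_0^\infty\phi(u)\,u^{-3/2}\,du .
\]
In case (b) put $a=1+\sqrt{1-\gamma}$. We use $\phi(u)\le u$ for $u\le a$ and $\phi(u)\le2-\gamma/u$ for $u>a$. Since $\gamma=2a-a^2$, this gives
\begin{equation}\label{eq:integral}
\E\sqrt W\le\frac12a^{1/2}+a^{-1/2}-\frac\gamma6a^{-3/2}=A(a).
\end{equation}

In case (a) put $\delta=2-\E W$ and $a=1+2^{-3/2}$. We use $\phi(u)\le u$ on $(0,a]$, the assumption in the form $\phi(u)\le2+\delta-1/u$ on $(a,4a]$, and $\phi(u)\le\E W=2-\delta$ on $(4a,\infty)$. The last two intervals have equal mass under $u^{-3/2}du$, so $\delta$ cancels. Moreover $\int_a^{4a}u^{-5/2}du=\frac78\int_a^\infty u^{-5/2}du$. We arrive at the middle expression of \eqref{eq:integral} with $\gamma=7/8$. It equals $A(a)$, because $a=1+\sqrt{1-7/8}$.
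\end{proof}

\section{Analysis of the clique problem}\label{sec:clique}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Write $\ell=\log_{1/p}n$, with $p=1/2$ in part (a). We may assume $1<x<2$. Suppose that along a subsequence an algorithm finds a clique of size $k=\lceil x\ell\rceil$ with probability bounded away from zero. Consider the partite model with $F=K_k$, $m=\lfloor n/k\rfloor$ and $p_{ab}=p$.

The guesser completes $G$ to a graph on $n$ vertices, including each pair not yet decided with probability $p$, and runs the algorithm after a random relabeling. Given $T=t$, the completed graph is $\G(n,p)$ conditioned on $t$ being a clique. As in the proof of Lemma~\ref{lem:profile}, the success probability is at least
\[
m^{-k}\,p^{-\binom k2}\,e^{-O(k)}\ge n^{-(x-x^2/2+o(1))\ell}.
\]
We apply Theorem~\ref{thm:guess} with $\rho_{ab}=1$. For any admissible $q$ and $r$ it gives
\begin{equation}\label{eq:clique}
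x-\frac{x^2}2\ge\limsup\frac{r^2\log q}{2\ell\log n}.
\end{equation}

For (a), fix a prime $q\ge20/(\beta\log2)$ and let $r=\lfloor0.9\beta\log_qn\rfloor$, so that $k-r\to\infty$. Here $\lambda_{ab}=2$ and $k\le2\log_2n$. Hence $\Gamma\le e^{k/q}\le n^{\beta/10}$ and $q^r\Gamma\le n^\beta=m^{\beta+o(1)}$. The right side of \eqref{eq:clique} equals $0.405\beta^2/\log_2q$, so \eqref{eq:clique} fails when $x$ is close to $2$. For $\beta=1/2$ we can take $q=61$. The right side then exceeds $0.016$, while the left side at $x=1.99$ is $0.00995$.

For (b), take a prime $q\in[p^{-1/2},2p^{-1/2}]$ and $r=\lfloor\log m/(2\log q)\rfloor=(1+o(1))\ell$. Then $k-r\to\infty$, since $x>1$. Here $\lambda_{ab}=p^{-1/2}\le q$, so $\Gamma\le2^k=m^{o(1)}$. The right side of \eqref{eq:clique} equals $1/4$, which forces $x\le1+1/\sqrt2$.
\end{proof}

\section{Analysis of guessing algorithms}\label{sec:guess}

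This section contains the proof of Theorem~\ref{thm:guess}. The first three subsections carry out the three steps described in the introduction. None of them uses a hardness hypothesis.

\subsection{Short descriptions of the planted transversal}

A guesser might owe all of its success to a tiny fraction of the instances. We first spread the success over almost all of them.

\begin{lemma}\label{lem:spread}
Suppose that $\pr_{m,\bp}$ has a guesser with success probability $\zeta\ge\exp(-O(\log^2m))$, and let $m'=\lfloor m/\log^3m\rfloor$. Then there is a guesser $B'$ such that, w.h.p.\ over $(G',T')\sim\pr_{m',\bp}$, the probability over the coins of $B'$ that $B'(G')=T'$ is at least $\zeta/2$.
\end{lemma}

\begin{proof}
Let $B$ be the given guesser. By relabeling each part at random, we may assume that its success probability given $T=t$ equals $\zeta$ for every $t$. The guesser $B'$ maps each part of $G'$ into a part of size $m$ by a uniform injection. Denote these injections collectively by $\iota$. It samples all pairs outside the image independently with the probabilities $p_{ab}$, runs $B$ on the resulting graph $G$, and pulls the answer back. Put $T=\iota(T')$. The pair $(G,T)$ has law $\pr_{m,\bp}$, and given $T$ the graph $G$ is independent of $(\iota,T')$.

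Condition on $T$ and $T'$. Let $\mu$ be the product law of the indicators of the non-planted pairs of $G$. Let $\nu$ be their law given that $B$ succeeds. Then $\nu\le\mu/\zeta$, so $\KL(\nu\|\mu)\le\log(1/\zeta)$. Order the pairs and use the chain rule to write $\KL(\nu\|\mu)=\sum_e\kappa_e$. Here $\kappa_e\ge0$ is the expected divergence of coordinate $e$ given all earlier coordinates. Since $\mu$ is a product measure and divergence is convex, conditioning on fewer coordinates can only decrease this term. Thus the marginals on any set $E$ of pairs satisfy
\[
\KL(\nu_E\|\mu_E)\le\sum_{e\in E}\kappa_e .
\]

Let $E$ be the set of non-planted pairs in the image of $\iota$. Each non-planted pair has an endpoint outside $T$, so it belongs to $E$ with probability at most $m'/m$. By the inequalities of Pinsker and Jensen,
\[
\E_\iota\|\nu_E-\mu_E\|_1\le\sqrt{2(m'/m)\log(1/\zeta)}=o(1).
\]
The conditional success probability given $(G',\iota)$ is $\zeta$ times the density $d\nu_E/d\mu_E$, evaluated at the image of $G'$. Let $f(G',T')$ be the success probability of $B'$ given $(G',T')$. Averaging over $\iota$, $T$ and $T'$, we obtain $\E|f/\zeta-1|=o(1)$, and the lemma follows.
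\end{proof}

\begin{prop}\label{prop:short}
In the setting of Lemma~\ref{lem:spread}, let $S=\lceil m'/\zeta\rceil$. There is a deterministic circuit $\Dec$ of polynomial size such that, w.h.p.\ over $(G',T')\sim\pr_{m',\bp}$, we have $\Dec(G',j)=T'$ for some $j\in\{1,\ldots,S\}$. Here $j$ is written in binary.
\end{prop}

\begin{proof}
Suppose that $B'$ uses $w$ coins, where we may assume $2^w>S$. Identify strings of $w$ bits with elements of $\F_{2^w}$. Choose $y_0,y_1\in\F_{2^w}$ uniformly, and let $\Dec(G',j)$ be the output of $B'$ with coins $y_0+jy_1$. These $S$ strings are uniform and pairwise independent. If $f(G',T')\ge\zeta/2$, then by Chebyshev's inequality the probability that none of them yields $T'$ is at most $2/(S\zeta)\le2/m'$. It remains to fix $y_0$ and $y_1$ by averaging.
\end{proof}

\subsection{The decoy distribution}

Fix $\epsilon>0$ and parameters as in Theorem~\ref{thm:guess}, with $q^r\Gamma\le m^{\beta+o(1)}$. Set
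\[
\theta=q^rm^{-1-3\epsilon}.
\]
Since $\Gamma\ge1$, we have $\theta\to0$. A \emph{label} is a pair $(c,x)\in\F_q^r\times\F_q^r$. Two labels $(c,x)$ and $(c',x')$ are \emph{orthogonal} if $x\cdot c'=c\cdot x'$. Some vertices will be \emph{marked}, and marked vertices carry labels. Edges are generated as follows.

\medskip\noindent\textbf{Edge rule.} \emph{For $ab\in F$, a pair in $P_a\times P_b$ is an edge with probability $\rho_{ab}$ if both vertices are marked and their labels are orthogonal, and with probability $p_{ab}$ otherwise. Different pairs are independent.}

\medskip
If $F=K_{k,k}$, let $\mathcal X$ be the set of all $r\times r$ matrices over $\F_q$. For $X\in\mathcal X$, put $X_a=X$ for $a$ on the first side of $F$ and $X_a=X^{\top}$ for $a$ on the second. If $F=K_k$, let $\mathcal X$ be the set of symmetric matrices and put $X_a=X$ for all $a$. In both cases $|\mathcal X|=q^d$, and $X_b=X_a^{\top}$ whenever $ab\in F$. Consequently, for $ab\in F$ and any vector $c_b$,
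\begin{equation}\label{eq:orth}
(c,x)\text{ is orthogonal to }(c_b,X_bc_b)\quad\Longleftrightarrow\quad(x-X_ac)\cdot c_b=0 .
\end{equation}

The \emph{decoy distribution} $\Q$ is sampled in three steps.
\begin{enumerate}
\item Choose a transversal $T$, a matrix $X\in\mathcal X$ and vectors $c_a\in\F_q^r$, uniformly and independently. Mark each $T_a$ and give it the label $(c_a,X_ac_a)$.
\item Mark every other vertex independently with probability $\theta$. Give each newly marked vertex of $P_a$ an independent label $(c,x)$, uniform subject to $x\ne X_ac$.
\item Join $T_a$ and $T_b$ for all $ab\in F$. Generate the remaining pairs by the edge rule, and call the resulting graph $G$.
\end{enumerate}
By \eqref{eq:orth}, the labels of $T_a$ and $T_b$ are orthogonal for all $ab\in F$. A list of $h$ uniform labels has the form prescribed in step 1 with probability about $q^{d-rh}$. The factor $q^d$, which comes from the freedom in $X$, is what makes $T$ hard to describe.

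\begin{prop}\label{prop:long}
For every function $\mathcal L$ which assigns to each graph a set of at most $S$ transversals,
\[
\Q\big(T\in\mathcal L(G)\big)\le o(1)+\frac{4\,m^{3\epsilon h}S}{D}.
\]
\end{prop}

\begin{proof}
Let $\xi$ consist of the marks, the labels and the graph. We compare $\Q$ with a law $\M$ of $\xi$ which involves no transversal. Under $\M$ all vertices are marked independently with probability $\theta$, labels are independent and uniform, and all pairs follow the edge rule.

Call $(\xi,T)$ \emph{good} if at most $q^r$ vertices outside $T$ are marked, and the vectors $c_a$ span $\F_q^r$. In the second condition $a$ ranges over the first side of $K_{k,k}$, or over all of $K_k$. Under $\Q$, the first condition fails with probability at most $hm\theta/q^r=hm^{-3\epsilon}=o(1)$. The second fails with probability at most $q^{r-k}=o(1)$, by a union bound over hyperplanes.

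Let $(\xi,t)$ be a good pair with positive probability. The labels of $t$ determine $X$. The ratio $\Q(\xi\mid T=t)/\M(\xi)$ is therefore a product of four factors.
\begin{itemize}
\item The marks of $t$ contribute $\theta^{-h}$.
\item The labels of $t$ have probability $q^{-rh-d}$ under $\Q$ and $q^{-2rh}$ under $\M$. They contribute $q^{rh-d}$.
\item The other labels contribute at most $(1-q^{-r})^{-q^r}\le4$.
\item The edges inside $t$ contribute $\prod\rho_{ab}^{-1}$, since their endpoints have orthogonal labels.
\end{itemize}
Since $T$ is uniform,
\[
\Q(\xi,T=t)\le4\Big(\frac{q^r}{m\theta}\Big)^h\frac{\M(\xi)}{D}=\frac{4\,m^{3\epsilon h}}{D}\,\M(\xi).
\]
Summing over the good pairs with $t\in\mathcal L(G)$ proves the claim.
\end{proof}

\subsection{Hiding the decoys in a planted clique}

Let $N=h(m-1)=m^{1+o(1)}$. Let $\pi_i=N^{-\epsilon}i^{-1/2}$ in case (G), and $\pi_i=N^{\beta-1-\epsilon}$ in case (U). A map from graphs $R$ on $N$ vertices to pairs $(G,T)$ is a \emph{projection} if $T$ is constant and each edge indicator of $G$ depends on at most one edge indicator of $R$.

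\begin{prop}\label{prop:hide}
There is a random projection $\Psi$, independent of $R$, with the following properties, where distances are in total variation.
\begin{enumerate}
\item[(a)] If $R\sim\G(N,p)$, the law of $\Psi(R)$ is within $o(1)$ of $\pr_{m,\bp}$.
\item[(b)] If $R\sim\G(N,p,\pi)$, the law of $\Psi(R)$ is within $o(1)$ of the law of $(G,T)$ under $\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
We first examine what the edges incident to $T$ reveal about the marks under $\Q$. Condition on the outcome of step 1. For $v\in P_a\setminus\{T_a\}$, let the \emph{pattern} $z_v$ be the vector of indicators of the pairs $vT_b$, for $ab\in F$. If $v$ is unmarked, then $z_v$ has the product law $\mu_a$ with parameters $p_{ab}$. If $v$ is marked and has label $(c,x)$, then $w=x-X_ac$ is a uniform nonzero vector. By \eqref{eq:orth}, given $w$ the pattern has the product law with parameter $\rho_{ab}$ where $w\cdot c_b=0$, and $p_{ab}$ elsewhere. Let $g_a$ be the density with respect to $\mu_a$ of the pattern of a marked vertex.

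Let $\|\cdot\|$ denote the norm of $L^2(\mu_a)$ in case (G), and of $L^\infty(\mu_a)$ in case (U). In both cases $\lambda_{ab}$ is the norm of the density of Bernoulli$(\rho_{ab})$ with respect to Bernoulli$(p_{ab})$. The norm is multiplicative over independent coordinates, so the triangle inequality gives
\[
\|g_a\|\le\E_w\prod_{b:\ ab\in F,\ w\cdot c_b=0}\lambda_{ab}.
\]
For fixed $w\ne0$, the events $w\cdot c_b=0$ are independent under the randomness of step 1, and each has probability $1/q$. Hence $\E\|g_a\|\le\Gamma$. By Markov's inequality, with probability at least $1-1/h$ we have $\|g_a\|\le h^2\Gamma$ for every $a$. For large $m$ this implies
\begin{equation}\label{eq:norm}
\theta\|g_a\|\le m^{\beta-1-2\epsilon}\qquad\text{for every }a .
\end{equation}
We assume \eqref{eq:norm} and draw two consequences.

First, the patterns are independent, with densities $1-\theta+\theta g_a$ with respect to $\mu_a$. The $\chi^2$-divergence of each from $\mu_a$ is at most $\theta^2\|g_a\|^2\le m^{-1-4\epsilon}$. The $\chi^2$-divergence of their joint law from the product of the $\mu_a$ is therefore at most
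\begin{equation}\label{eq:chi}
(1+m^{-1-4\epsilon})^N-1=o(1).
\end{equation}

Second, given the patterns, the vertices outside $T$ are marked independently, with probabilities
\[
\theta_v=\frac{\theta g_a(z_v)}{1-\theta+\theta g_a(z_v)},\qquad v\in P_a\setminus\{T_a\}.
\]
Number these vertices $1,\ldots,N$ in decreasing order of $\theta_v$. We claim that w.h.p.
\begin{equation}\label{eq:dominate}
\theta_v\le\pi_v\qquad\text{for }v=1,\ldots,N .
\end{equation}
In case (U), \eqref{eq:norm} gives $\theta_v\le2m^{\beta-1-2\epsilon}\le N^{\beta-1-\epsilon}$. In case (G), a fixed vertex of $P_a$ satisfies
\[
\E\theta_v^2=\E_{\mu_a}\frac{\theta^2g_a^2}{1-\theta+\theta g_a}\le2\theta^2\|g_a\|^2\le2m^{-1-4\epsilon}.
\]
So w.h.p.\ $\sum_v\theta_v^2\le N^{-2\epsilon}$, and then the $i$th largest $\theta_v$ is at most $N^{-\epsilon}i^{-1/2}$. This proves \eqref{eq:dominate}.

We now define $\Psi$. Sample step 1 and the patterns as under $\Q$. This decides all pairs which meet $T$, the pairs $T_aT_b$ with $ab\in F$ being edges. If \eqref{eq:norm} or \eqref{eq:dominate} fails, which has probability $o(1)$, let $\Psi$ be any constant map. Otherwise identify the vertices outside $T$ with those of $R$ by the numbering above. Independently for each such $v$, declare $v$ \emph{active} with probability $\theta_v/\pi_v$. Give each active $v$ a label, drawn from the conditional law of its label under $\Q$ given step 1, given $z_v$, and given that $v$ is marked.

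Consider a pair $vv'\in P_a\times P_b$ outside $T$, where $ab\in F$. If $v$ or $v'$ is not active, make it an edge of $G$ with probability $p_{ab}$. If both are active, let $\sigma=\rho_{ab}$ when their labels are orthogonal and $\sigma=p_{ab}$ otherwise. Make the pair an edge with probability
\[
\sigma\quad\text{if $vv'$ is an edge of $R$},\qquad\qquad\frac{p_{ab}-p\sigma}{1-p}\quad\text{if it is not}.
\]
The second number lies in $[0,1]$ because $p\le p_{ab}\le1/2$. All pairs are treated independently. By sampling the outcome for both alternatives in advance, we make $\Psi$ a random projection independent of $R$.

Suppose $R\sim\G(N,p)$. Whatever the labels and patterns are, the pairs outside $T$ are independent edges with probabilities $p\sigma+(p_{ab}-p\sigma)=p_{ab}$. Together with \eqref{eq:chi}, this proves (a).

Suppose $R\sim\G(N,p,\pi)$. Call $v$ marked if it is active and belongs to the planted clique. Given step 1 and the patterns, vertices are marked independently with probabilities $\theta_v$, and the marked ones have the same label distribution as under $\Q$. A pair of marked vertices is an edge of $R$, so it becomes an edge of $G$ with probability $\sigma$. Every other pair becomes an edge with probability $p_{ab}$, as in the previous paragraph. These events are independent, so the edge rule holds. This proves (b).
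\end{proof}

\subsection{Constructing the refuter. Proof of Theorem~\ref{thm:guess}}

\begin{proof}[Proof of Theorem~\ref{thm:guess}]
Suppose that the conclusion fails. Then for some $\epsilon>0$, along a subsequence, a guesser has success probability $\zeta\ge m^{4\epsilon h}/D$. We have $\log(1/\zeta)\le r^2\log q=O(\log^2m)$, because $r\le k=O(\log m)$ and $q^r\le m$. So Proposition~\ref{prop:short} applies.

Replace $m$ by $m'=m^{1-o(1)}$. This preserves the assumptions of the theorem and the inequality $\zeta\ge m^{4\epsilon h}/D$. We now have a polynomial size circuit $\Dec$ and a number $S\le2m/\zeta$ such that the set
\[
\mathcal L(G)=\{\Dec(G,j):1\le j\le S\}
\]
contains $T$ w.h.p.\ under $\pr_{m,\bp}$. On the other hand, since $h\to\infty$, Proposition~\ref{prop:long} gives
\[
\Q\big(T\in\mathcal L(G)\big)\le o(1)+8m^{1-\epsilon h}=o(1).
\]

Take $\Psi$ from Proposition~\ref{prop:hide}. Let $\mathcal V(R,j)$ compute $(G,T)=\Psi(R)$, and output $1$ exactly when $1\le j\le S$ and $\Dec(G,j)=T$. A suitable $j$ exists with probability $1-o(1)$ for $R\sim\G(N,p)$, and with probability $o(1)$ for $R\sim\G(N,p,\pi)$. The sum of the two error probabilities is $o(1)$ on average over $\Psi$, so it is $o(1)$ for some fixed projection. For that projection $\mathcal V$ is a circuit of size $N^{O(1)}$, and hence a refuter. Since $p=N^{-o(1)}$, this contradicts Hypothesis G in case (G) and Hypothesis U$(\beta)$ in case (U).
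\end{proof}

\section{Conclusions and Open Questions}\label{sec:open}

Under Hypothesis G, and for growing $k=o(\log n)$, the polynomial time threshold for the submatrix problem lies between $4/3$ and $1.3487$. We have not closed this interval. By Theorem~\ref{thm:sharp} it would suffice to double the exponent in our guessing bound. The loss arises because a planted clique can hide only about $\sqrt n$ vertices, so a different way of hiding decoys seems to be needed. The analogous improvement for $F=K_k$ would give the greedy threshold in Theorem~\ref{thm:clique}(b).

Our construction provides only $\exp(O(\log^2n))$ decoys. It therefore gives no constant factor gap when $k$ is much larger than $\log n$, nor for models with exponentially many solutions, such as spin glasses and sparse independent sets. Are there hidden families of decoys in those settings?

Finally, one would like to weaken the hypotheses. Can Hypothesis G be derived from U$(1/2)$? Is it enough to exclude certificates which are sound for every graph containing a large clique, rather than for most planted graphs? The most interesting question is whether the ordinary planted clique conjecture, without nondeterminism, already implies a constant factor gap.

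\end{document}
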